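\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\def\IF{{\mathbb F}}
\def\IZ{{\mathbb Z}}
\def\n{\noindent}
\def\wt{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Simple cocompact lattices with a Kazhdan factor]{Simple cocompact lattices in products with a Kazhdan factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

By a theorem of Margulis \cite{Ma}, an irreducible lattice in a product of two non-compact simple algebraic groups over local fields is arithmetic. Burger and Mozes \cite{BuMo1}, \cite{BuMo2} found that this breaks down for groups of automorphisms of trees: a product of two such groups can contain a cocompact lattice with dense projections which is a simple group.

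\medskip
Much work has since gone into deciding how much of the classical theory survives for products of simple locally compact groups. The normal subgroup theorem holds for cocompact lattices with dense projections \cite{BaSh}. So does H.C. Wang's theorem on discrete overgroups, proved for a class of groups acting on trees in \cite{BuMo3} and for compactly generated simple factors in \cite{CaLe}; some hypothesis on the factors is needed \cite{CaVa}.

\medskip
It is natural to ask whether arithmeticity returns when a factor has Kazhdan's property (T). For non-uniform lattices it does not, as the Kac--Moody groups of Caprace and R\'emy show \cite{CaRe}. For the simple cocompact lattices of \cite{BuMo2}, \cite{Ra} and \cite{AmLa}, however, both factors act properly on trees or CAT(0) square complexes, which excludes property (T). The simple Kazhdan lattices obtained by Titz Mite, Witzel and L\'ecureux \cite{LeWi} act on irreducible buildings and not on products. To our knowledge, in all published examples of cocompact lattices with dense projections in a product of two non-compact simple groups, a factor with property (T) is an algebraic group.

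\medskip
We show that a Kazhdan factor forces neither arithmeticity nor the existence of a non-trivial finite quotient. The precise statement is Theorem~\ref{thm:main}, which has the following consequence.

\begin{theorem}\label{theo0.1}
For every prime $p$ there exist a regular tree $T$, a closed simple subgroup $G<\Aut T$ acting $2$-transitively on $\partial T$, and a non-discrete, compactly generated, topologically simple, locally pro-$p$ group $S$ with property {\rm (T)}, such that $S\times G$ contains a cocompact lattice with dense projections which is a simple group.
\end{theorem}

Here locally pro-$p$ means that some open subgroup is pro-$p$. The group $G$ is one of the universal groups of \cite{BuMo1}. The group $S$ is neither algebraic nor a Kac--Moody group, as the first of the following corollaries shows. In particular, a cocompact lattice with dense commensurator in a simple Kazhdan group need not be arithmetic.

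\begin{corollary}\label{cor0.2}
The group $S$ contains a residually finite cocompact lattice which has dense commensurator and is not linear over any field. Moreover, $S$ has no continuous, proper, cocompact isometric action on a proper {\rm CAT(0)} space.
\end{corollary}

The simple groups of Burger and Mozes are amalgams of free groups over subgroups of finite index. The free groups can be replaced by Kazhdan groups.

\begin{corollary}\label{cor0.3}
There are simple groups $H_1*_{\Lambda}H_2$, where $H_1$ and $H_2$ are infinite residually finite groups with property {\rm (T)} and $\Lambda$ is a proper subgroup of finite index in both.
\end{corollary}

Finally, these examples arise within the class of locally quasi-primitive lattices in products of two trees studied in \cite{BuMo3}. Recall that a permutation group is quasi-primitive if its non-trivial normal subgroups are transitive, and that the quasi-center $QZ(H)$ of a locally compact group $H$ consists of the elements with open centralizer.

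\begin{corollary}\label{cor0.4}
There are regular trees $T_1,T_2$, closed non-discrete locally quasi-primitive groups $G_k<\Aut T_k$, and a lattice in $G_1\times G_2$ with dense projections acting simply transitively on the squares of $T_1\times T_2$, such that $G_1/QZ(G_1)\cong S$.
\end{corollary}

Our construction gives property (T) for one factor only, and it does not address the question on covolumes raised in \cite{BuMo3}. It also leaves open the following.

\begin{question}
Are the lattices of Theorem~\ref{thm:main} finitely presented? Is there a simple cocompact lattice with dense projections in a product of two non-discrete simple groups which both have property {\rm (T)}?
\end{question}

\begin{example}\rm
Let $V=\IF_{16}^{\,4}$, and write the elements of the free product $F=V*V$ as words $a_1b_1\cdots a_nb_n$, with the $a_r$ in the first factor and the $b_r$ in the second. Let $\Gamma$ be the group of permutations of $F$ generated by the left translations, by the automorphisms coming from $\SL(V)\times\SL(V)$, and by the two substitutions
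\begin{align*}
a_r^{(1)}&\longmapsto a_r^{(1)}+\big(b_1^{(3)}+\dots+b_{r-1}^{(3)}\big)\,a_r^{(2)}\qquad(1\le r\le n),\\
b_r^{(1)}&\longmapsto b_r^{(1)}+\big(a_1^{(3)}+\dots+a_{r}^{(3)}\big)\,b_r^{(2)}\qquad(1\le r\le n),
\end{align*}
where superscripts denote coordinates. Then $\Gamma$ is a simple lattice as in Theorem~\ref{theo0.1} with $p=2$, and the stabilizer of $e\in F$ has property (T). This stabilizer is generated by a bireversible automaton. The first Kazhdan groups of that kind, found by Glasner and Mozes \cite{GlMo}, are arithmetic.
\end{example}

\section{Two general criteria}

We write $[g,h]=ghg^{-1}h^{-1}$. Say that subgroups $A,B$ of a group form a \emph{Heisenberg pair} over $\IF_q$ if there are homomorphisms $\alpha,\beta,\zeta$ defined on $(\IF_q,+)$, whose images are $A$, $B$ and a central subgroup of $\langle A,B\rangle$, such that $[\alpha(s),\beta(t)]=\zeta(st)$. The group $\langle A,B\rangle$ is then finite.

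The first criterion is a case of the method of Dymara--Januszkiewicz \cite{DyJa}, Ershov--Jaikin-Zapirain \cite{ErJa} and Kassabov \cite{Ka}. We include its short proof.

\begin{proposition}\label{prop1.1}
Let $\Lambda$ be generated by finite subgroups $A_1,\dots,A_m$, each of which commutes with all but at most $k$ of the others. Assume that any two which do not commute form a Heisenberg pair over $\IF_q$. If $q>k^2$, then $\Lambda$ has property {\rm (T)}.
\end{proposition}

\begin{proof}
Put $\varepsilon=q^{-1/2}$. Let $A,B$ be a Heisenberg pair. In a non-trivial irreducible unitary representation of $\langle A,B\rangle$, let $P$ and $P'$ be the projections onto the vectors fixed by $A$ and by $B$. We claim that $\|PP'\|\le\varepsilon$.

The element $\zeta(t)$ acts by a scalar $\chi(t)$. If $\chi$ is trivial, the representation is a non-trivial character and $PP'=0$. Otherwise, let $v$ and $w$ be unit vectors fixed by $A$ and $B$ respectively. Then $\alpha(s)\beta(t)v=\chi(st)\beta(t)v$, so the $q$ vectors $\beta(t)v$ are orthonormal. Each has inner product $\langle v,w\rangle$ with $w$, whence $q|\langle v,w\rangle|^2\le1$. This proves the claim, and it follows that $\|P+P'\|\le1+\varepsilon$.

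Now take any unitary representation of $\Lambda$, and let $Q_r$ be the projection onto the orthogonal complement of the $A_r$-fixed vectors. If $A_r$ and $A_s$ commute, then $Q_rQ_s\ge0$. If not, the spectrum of $Q_r+Q_s$ lies in $\{0\}\cup[1-\varepsilon,2]$ by the above, so
\[
Q_rQ_s+Q_sQ_r\ge-\varepsilon\,(Q_r+Q_s).
\]
Hence $\Delta=\sum_rQ_r$ satisfies $\Delta^2\ge(1-k\varepsilon)\Delta$. The kernel of $\Delta$ is the space of $\Lambda$-fixed vectors. If it is zero, then $\Delta\ge1-k\varepsilon>0$, and there are no almost invariant vectors.
\end{proof}

The second criterion disposes of discrete normal subgroups in a factor. We denote by $E(Y)$ the set of geometric edges of a graph $Y$, and by $H(y)$ the stabilizer of $y\in E(Y)$ in a group $H<\Aut Y$.

\begin{proposition}\label{prop1.2}
Let $Y$ be a connected locally finite graph, $T$ a regular tree of degree at least $3$, and $S<\Aut Y$, $G<\Aut T$ closed subgroups acting without inversions. Let $\Gamma<S\times G$ have dense projections and act simply transitively on $E(Y)\times E(T)$. Fix $y_0\in E(Y)$, put $U=S(y_0)$, and assume that
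\begin{itemize}
\item[{\rm (a)}] $G$ is topologically simple and $\pr_2$ is injective on $\Gamma$;
\item[{\rm (b)}] $U$ is an infinite pro-$p$ group;
\item[{\rm (c)}] no proper closed normal subgroup of $S$ meets $U$ non-trivially.
\end{itemize}
Then every proper closed normal subgroup of $S$ is finite and central.
\end{proposition}

\begin{proof}
Fix $o\in E(T)$. The group $F=\Gamma\cap(U\times G)$ acts simply transitively on $E(T)$, so it is finitely generated. Its first projection is dense in $U$, so $U$ is topologically finitely generated.

Let $Z$ be a proper closed normal subgroup of $S$. By (c) it meets $U$ trivially, and so it is discrete. Put
\[
\Gamma^*=(Z\times\{e\})\,\Gamma,\qquad D=\Gamma^*\cap\big(U\times G(o)\big).
\]

\medskip\n
{\bf Claim:} $D$ is locally finite.

\medskip
Take finitely many elements $(z_ks_k,g_k)$ of $D$, with $z_k\in Z$ and $(s_k,g_k)\in\Gamma$. Elements of a discrete normal subgroup have open centralizers, so some open normal subgroup $U'$ of $U$ commutes with all the $z_k$. As $z_ks_k\in U$, each $s_k$ normalizes $U'$. Hence each $g_k$ normalizes $F'=\pr_2\big(\Gamma\cap(U'\times G)\big)$. This is a cocompact lattice in $\Aut T$. It is finitely generated and has trivial centralizer, so its normalizer is discrete. Since the $g_k$ lie in the compact group $G(o)$, they generate a finite group. Finally, $\pr_2$ is injective on $D$, by (a) and because $Z\cap U=\{e\}$. The claim follows.

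\medskip
The Frattini subgroup of the finitely generated pro-$p$ group $U$ is open, so every dense subgroup of $U$ contains a finitely generated dense subgroup. As $U$ is infinite, the claim shows that $\pr_1(D)$ is not dense in $U$. Thus the closure $H$ of $\Gamma^*$ is a proper subgroup of $S\times G$.

We deduce that $H$ is discrete, by the compactness argument of \cite[Prop.~2.2]{BuMo3}. Since $\Gamma$ has dense projections, $H$ meets each factor in a closed normal subgroup, and $H$ contains neither factor. By (a) and (c), $H$ therefore meets both $\{e\}\times G$ and $U\times\{e\}$ trivially.

Suppose that $H$ is not discrete. Then for every $\ell$ it has a non-trivial element $(a_\ell,b_\ell)$ such that $a_\ell\in U$ and $b_\ell$ fixes all edges within distance $\ell$ of $o$. Necessarily $a_\ell\ne e$, so $a_\ell$ fixes some edge and moves an adjacent one. The group $\Gamma\cap(S\times G(o))$ is transitive on $E(Y)$, and conjugating by its elements preserves the condition on $b_\ell$. We may thus assume that $a_\ell$ fixes $y_0$ and moves an edge adjacent to $y_0$. Any limit point of the $(a_\ell,b_\ell)$ is then a non-trivial element of $H\cap(U\times\{e\})$, a contradiction.

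So the cocompact lattice $\Gamma$ has finite index in $H$. It meets $Z\times\{e\}$ trivially by (a), hence $Z$ is finite. The centralizer of $Z$ is open and normal in $S$, and equals $S$ by (b) and (c).
\end{proof}

\section{The lattices}

Let $p$ be a prime, and let $q\ge11$ and $d\ge2$ be powers of $p$. Put $V=\IF_q^{\,d}$ and $L=\SL(V)$. Since $d$ is prime to $q-1$, the group $L$ is simple and non-abelian. We denote the standard basis of $V$ by $\mathbf e_1,\dots,\mathbf e_d$ and the coordinate functions by $\xi_1,\dots,\xi_d$. Throughout, the indices $i$ and $j$ satisfy $\{i,j\}=\{1,2\}$.

\medskip
Let $M_j=\{[v]_j:v\in V\}$ be a copy of the additive group $V$. Its elements are called letters of type $j$. Let $F=M_1*M_2$, and let $\sigma_j:F\to V$ be the homomorphism which sends $[v]_j$ to $v$ and kills $M_i$. The Bass--Serre tree $T$ of $F$ is regular of degree $q^d$. Its edges are the elements of $F$, and its vertices of type $j$ are the cosets $xM_j$. We write $o$ for the edge $e\in F$.

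Let $G<\Aut T$ be the group of permutations $g$ of $F$ such that, for each vertex $P$, of type $j$ say, there is $g_P\in L$ with
\[
g\big(x[v]_j\big)=g(x)\,[g_Pv]_j\qquad(x\in P,\ v\in V).
\]
We have $(gh)_P=g_{hP}h_P$. An element $g$ is determined by $g(o)$ and the matrices $g_P$, and these can be prescribed arbitrarily. The elements with all $g_P=1$ are the left translations, and we identify them with $F$.

An element $g\in G(o)$ acts on a word $m_1\cdots m_n$, reduced or not, by applying to each letter $m_r$, of type $j$ say, the matrix of $g$ at the vertex $m_1\cdots m_{r-1}M_j$. Identities in $G(o)$ can therefore be checked letter by letter.

If the edge $x$ is given the color $\sigma_1(x)+\sigma_2(x)$, then $G$ becomes the type preserving subgroup of the universal group attached to the $2$-transitive group $V\rtimes L$. Hence $G$ is closed, non-discrete, compactly generated, $2$-transitive on $\partial T$, and simple (\cite{Ti}, \cite[\S3.2]{BuMo1}).

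\medskip
For a function $f:V\to L$, let $n_j(f)$ be the element of $G(o)$ whose matrix is $f(\sigma_i(x))$ at the vertex $xM_j$ and $1$ at all vertices of type $i$. It changes only letters of type $j$, so it preserves $\sigma_i$. Therefore $n_j$ is an injective homomorphism from $L^V$ to $G(o)$. Let $N_j$ be its image and put
\[
\Lambda=\langle N_1,N_2\rangle,\qquad\Gamma=\langle F,\Lambda\rangle.
\]
We regard the elements of $L$ as constant functions. The group $C=n_1(L)\,n_2(L)\cong L\times L$ acts on $F$ by automorphisms, so it normalizes $F$. Comparing matrices and images of $o$, we find for $x\in F$ and $c\in L$ that
\begin{align}
n_j(f)\,x&=x'\,n_j\big(f(\,\cdot+\sigma_i(x))\big),\qquad\text{where }x'=n_j(f)(x),\label{eq:rel}\\
n_i(c)\,n_j(f)\,n_i(c)^{-1}&=n_j(f\circ c^{-1}).\label{eq:const}
\end{align}
We will twice use the following case of \eqref{eq:rel}. If $f(0)=1$ and $u=[-v]_j[w]_i[v]_j[-w]_i$, then
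\begin{equation}\label{eq:u}
n_j(f)\,u\,n_j(f)^{-1}=[-v]_j\,[w]_i\,[f(w)v]_j\,[-w]_i.
\end{equation}

By \eqref{eq:rel} we have $\Gamma=F\Lambda$. As $F$ acts freely on $E(T)$, it follows that $F\cap\Lambda=\{e\}$ and $\Gamma(o)=\Lambda$. Likewise $\Gamma_j=FN_j$ is a group containing $F$ with finite index.

Let $Y$ be the coset graph with edge set $\Gamma/F$ and vertex set $\Gamma/\Gamma_1\sqcup\Gamma/\Gamma_2$. It is connected and regular of finite degree. We define $S$ to be the closure of the image of $\Gamma$ in $\Aut Y$. Let $y_0$ be the edge $F$. Its stabilizer $U=S(y_0)$ is the closure of the image of $F$.

The sets of edges at the two endpoints of $y_0$ are $E_j=\Gamma_j/F$. We identify $E_j$ with $L^V$ by $f\mapsto n_j(f)F$. Then $N_j$ acts by left multiplication, and \eqref{eq:rel} shows that
\begin{equation}\label{eq:local}
x\in F\text{ acts on }E_j\text{ by }f\longmapsto f(\,\cdot-\sigma_i(x)).
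\end{equation}
So the permutation group induced on $E_j$ by $\Gamma_j$, and hence by the corresponding vertex stabilizer in $S$, is the wreath product $L\wr V=L^V\rtimes V$. Its unique minimal normal subgroup is $L^V$, which is transitive. Thus it is quasi-primitive.

\medskip
We follow the route to simplicity laid out in \cite{BuMo2}, which combines a normal subgroup theorem with the absence of finite quotients. The normal subgroup theorem we need is a special case of the one of Bader and Shalom \cite{BaSh}.

\begin{theorem}\label{thm:NST}
Let $G_1,G_2$ be non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups, and let $\Gamma'<G_1\times G_2$ be a cocompact lattice with dense projections. Then every non-trivial normal subgroup of $\Gamma'$ has finite index.
\end{theorem}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $d=p^2$. Then
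\begin{itemize}
\item[{\rm (1)}] $\Gamma$ embeds diagonally in $S\times G$ as a cocompact lattice with dense projections, acting simply transitively on $E(Y)\times E(T)$;
\item[{\rm (2)}] $\Lambda$ embeds in $S$ as a cocompact lattice, and $\Lambda$ and $S$ have property {\rm (T)};
\item[{\rm (3)}] $U$ is an infinite pro-$p$ group and $S$ is topologically simple;
\item[{\rm (4)}] $\Gamma$ is simple.
\end{itemize}
\end{theorem}

The proof rests on four lemmas. The first holds for all $d$ as above, and will be used for $d=p$ as well as for $d=p^2$. It exploits the simplicity of $L$ in the manner of \cite[\S3.3]{BuMo1}.

\begin{lemma}\label{lem:dense}
$\Gamma$ is dense in $G$.
\end{lemma}

\begin{proof}
By a ball of diameter $k$ we mean the set of vertices within distance $k/2$ of a point $z$, where $z$ is a vertex if $k$ is even and the midpoint of an edge if $k$ is odd. We prove the following by induction on $k$.

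\medskip\n
$(*_k)$\quad For every ball $B$ of diameter $k$ and every $g\in G$, some element of $\Gamma$ agrees with $g$ on all edges having an endpoint in $B$.

\medskip
For $k\le1$ this holds because $\Gamma$ contains $F$ and $C$. Let $k\ge2$, let $B^\circ$ be the ball of diameter $k-2$ with the same center $z$ as $B$, and put $\partial B=B\setminus B^\circ$. Let $K<\Gamma$ be the subgroup fixing all edges with an endpoint in $B^\circ$. By $(*_{k-2})$ it suffices to show that the homomorphism
\[
K\longrightarrow L^{\partial B},\qquad\gamma\longmapsto(\gamma_P)_{P\in\partial B},
\]
is onto. A subgroup of a finite product of finite perfect groups is the whole product if it maps onto the product of any two factors \cite[Lemma~3.3]{Ri}. So we fix distinct $P,P'\in\partial B$ and consider the image $J$ of $K$ in the corresponding $L\times L$.

Moving $z$ by $1/2$ towards $P$ gives the center of a ball of diameter $k-1$. This ball contains $B^\circ$ and all vertices of $\partial B$ in the same component of $T\setminus\{z\}$ as $P$. Hence, by $(*_{k-1})$, the group $J$ maps onto each factor, and $J=L\times L$ unless $z$ separates $P$ from $P'$.

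Suppose that $J\ne L\times L$. Then $P$ and $P'$ are at distance $k$, with midpoint $z$, and $J$ is the graph of an automorphism of $L$ by Goursat's lemma. Any $\gamma\in\Gamma$ fixing $P$ and $P'$ fixes $z$ and so normalizes $K$. Thus $(\gamma_P,\gamma_{P'})$ normalizes $J$. As $L$ has trivial center, we conclude that
\begin{equation}\label{eq:linked}
\gamma_{P'}=1\ \text{ implies }\ \gamma_P=1,\qquad\text{for all $\gamma\in\Gamma$ fixing $P$ and $P'$.}
\end{equation}

Property \eqref{eq:linked} is shared by all $\Gamma$-translates of the pair $(P,P')$. Let $j$ be the type of $P$. The group $G$ is transitive on the geodesic paths of length $k$ starting at a vertex of type $j$, and every edge between $P$ and $P'$ has an endpoint in $B^\circ$. By $(*_{k-2})$ we may therefore assume that $P=M_j$, and that the edges from $P$ to $P'$ are the prefixes of the alternating word
\[
[\mathbf e_2]_i\,[\mathbf e_1]_j\,[\mathbf e_1]_i\,[\mathbf e_1]_j\cdots
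\]
of $k-1$ letters. Every non-empty prefix $x$ has $\sigma_i(x)\ne0$. Choose $f$ with $f(0)\ne1$ and $f(w)=1$ for all $w\ne0$. Then $n_j(f)$ has a non-trivial matrix at $P$ and the matrix $1$ at every other vertex of the path. It fixes the path, and this contradicts \eqref{eq:linked}.
\end{proof}

From now on $d=p^2$. As in \cite{Wi} and \cite{BuMo2}, the obstruction to finite quotients comes from a smaller group sitting inside $\Gamma$.

\begin{lemma}\label{lem:finite}
$\Gamma$ has no non-trivial finite quotient.
\end{lemma}

\begin{proof}
Write $V=V'\oplus V''$ with $\dim V'=p$, and let $\SL(V')$ act trivially on $V''$. Let $F'<F$ be generated by the letters of both types with values in $V'$. Let $\Lambda'$ be generated by the $n_1(f)$ and $n_2(f)$ for which $f$ takes values in $\SL(V')$ and is invariant under translation by $V''$.

By \eqref{eq:rel}, $\Gamma'=F'\Lambda'$ is a group, and $\Gamma'(o)=\Lambda'$. It preserves the subtree $T'$ with edge set $F'$, and acts on $T'$ as the group obtained from our construction with $V'$ in place of $V$. By Lemma~\ref{lem:dense}, the closure $G'$ of its image in $\Aut T'$ is an infinite simple group.

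Let $K$ be a normal subgroup of finite index in $\Gamma$. The closure of the image of $K\cap\Gamma'$ has finite index in $G'$, so it equals $G'$. Hence $K\cap\Gamma'$ is transitive on $E(T')$, that is,
\[
\Gamma'=(K\cap\Gamma')\,\Lambda'.
\]
Fix non-zero vectors $v\in V'$ and $w\in V''$. By \eqref{eq:rel}, $[w]_2$ commutes with $\Lambda'$. So modulo $K$ it commutes with all of $\Gamma'$, and in particular
\[
u=[-v]_1[w]_2[v]_1[-w]_2\in K.
\]
Choose $f\in L^V$ with $f(0)=1$ and $f(w)v\ne v$. By \eqref{eq:u},
\[
u^{-1}\,n_1(f)\,u\,n_1(f)^{-1}=[w]_2\,[f(w)v-v]_1\,[-w]_2\in K.
\]
Thus $K$ meets $M_1$ non-trivially, and conjugation by $C$ gives $M_1<K$.

By \eqref{eq:rel}, $M_iN_j$ is a group isomorphic to $L\wr V$, with unique minimal normal subgroup $N_j$. Hence $N_2<K$. Then $M_2=[n_2(L),M_2]<K$, and finally $N_1<K$. So $K=\Gamma$.
\end{proof}

Each $N_j$ is generated by linear substitutions together with a single one-parameter group of non-linear ones. Generators of this kind were used by Caprace and Kassabov \cite{CaKa} to prove property (T) for groups of tame polynomial automorphisms. The point here is that the non-linear generators for $N_1$ and $N_2$ can be chosen to commute.

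\begin{lemma}\label{lem:T}
$\Lambda$ has property {\rm (T)}.
\end{lemma}

\begin{proof}
For $a\ne b$ and $\psi:V\to\IF_q$ put $e^j_{ab}(\psi)=n_j(1+\psi E_{ab})$, where $E_{ab}$ is the matrix unit. These elements satisfy the usual relations between elementary matrices, in particular
\begin{equation}\label{eq:St}
[e^j_{ab}(\psi),e^j_{bc}(\psi')]=e^j_{ac}(\psi\psi')\qquad(a,b,c\text{ distinct}).
\end{equation}
Consider the $2d+2$ subgroups
\[
A_{j,a}=\{e^j_{a,a+1}(t):t\in\IF_q\}\quad(a\in\IZ/d\IZ),\qquad B_j=\{e^j_{12}(t\xi_3):t\in\IF_q\}.
\]

We first check that they generate $\Lambda$. The $A_{j,a}$ generate $C$. Conjugating $B_j$ by $C$ and using \eqref{eq:const}, we obtain $e^j_{ab}(\psi)$ for all $a\ne b$ and all linear forms $\psi$. By \eqref{eq:St} and additivity we obtain them for all polynomials $\psi$, that is, for all functions on $V$. These elements generate $N_j$.

Next, an element of $B_1$ or $B_2$ changes only the first coordinates of the letters of a word, by adding amounts which depend only on the second and third coordinates. Hence $B_1$ and $B_2$ commute. By \eqref{eq:const} and the relations between elementary matrices, all other pairs commute too, except for those appearing in the following list:
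\begin{align*}
[e^j_{a,a+1}(s),e^j_{a+1,a+2}(t)]&=e^j_{a,a+2}(st),\\
[e^j_{12}(s\xi_3),e^j_{23}(t)]&=e^j_{13}(st\,\xi_3),\\
[e^j_{d1}(s),e^j_{12}(t\xi_3)]&=e^j_{d2}(st\,\xi_3),\\
[e^i_{34}(s),e^j_{12}(t\xi_3)]&=e^j_{12}(-st\,\xi_4).
\end{align*}
In each line the right-hand side commutes with both subgroups on the left, so these are Heisenberg pairs over $\IF_q$.

The group $B_j$ fails to commute only with $A_{j,2}$, $A_{j,d}$ and $A_{i,3}$. As $d\ge4$, the group $A_{j,a}$ fails to commute only with $A_{j,a\pm1}$ and with at most one of $B_1,B_2$. Since $q>9$, Proposition~\ref{prop1.1} applies with $k=3$.
\end{proof}

\begin{lemma}\label{lem:normal}
$U$ is an infinite pro-$p$ group, and no proper closed normal subgroup of $S$ meets $U$ non-trivially.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, the stabilizer in $S$ of any edge induces a $p$-group on the adjacent edges. So if $U_k$ denotes the subgroup fixing all edges within distance $k$ of $y_0$, each $U_k/U_{k+1}$ is a $p$-group, and $U$ is pro-$p$.

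If $U$ were finite, the kernel of $\Gamma\to S$ would be a subgroup of finite index in $F$. It would be a non-trivial discrete subgroup of $G$, normal by Lemma~\ref{lem:dense}. This is impossible, as $G$ is simple and non-discrete.

Let $R$ be a closed normal subgroup of $S$ with $R\cap U\ne\{e\}$. Some element of $R$ fixes an edge and moves an adjacent one. After conjugating it, we see that $R\cap U$ acts non-trivially on $E_j$ for some $j$. As $L\wr V$ is quasi-primitive, $E_j$ lies in a single $R$-orbit.

We show that $R\cap U$ also acts non-trivially on $E_i$. Choose non-zero $v,w\in V$ and $f$ with $f(0)=1$ and $f(w)v\ne v$. Put $n=n_j(f)$, let $u$ be as in \eqref{eq:u}, and let $u'=nun^{-1}\in F$. We use the same symbols for the images of these elements in $S$. Since $\sigma_j(u)=0$, the element $u$ fixes $E_i$ pointwise by \eqref{eq:local}, so $u'$ fixes $nE_i$ pointwise. On the other hand $\sigma_j(u')=f(w)v-v\ne0$, so $u'$ acts non-trivially on $E_i$.

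As $ny_0\in E_j$, there is $r\in R$ with $ry_0=ny_0$, and then $rE_i=nE_i$. Thus $r^{-1}u'r$ fixes $E_i$ pointwise. The element $u'^{-1}r^{-1}u'r$ lies in $R\cap U$ and acts non-trivially on $E_i$, as required.

So $E_i$ also lies in a single $R$-orbit. As $R$ is normal and $Y$ is connected, $R$ is transitive on $E(Y)$. Therefore $S=RU$ and $S/R$ is profinite. The image of $\Gamma$ is dense in it, so $R=S$ by Lemma~\ref{lem:finite}.
\end{proof}

\medskip\n
{\bf Proof of Theorem~\ref{thm:main}.}
(1) The group $\Gamma$ is transitive on $E(Y)$, and the stabilizer $F$ of $y_0$ is simply transitive on $E(T)$. So $\Gamma$ is simply transitive on $E(Y)\times E(T)$, and it is a cocompact lattice. Its projections are dense by the definition of $S$ and by Lemma~\ref{lem:dense}.

(2) The group $\Lambda=\Gamma(o)$ is simply transitive on $E(Y)$, so it embeds in $S$ as a cocompact lattice. In particular $S$ is compactly generated. Now apply Lemma~\ref{lem:T} and the fact that a locally compact group has property (T) if one of its lattices does \cite[Theorem~1.7.1]{BHV}.

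(3) By Lemma~\ref{lem:normal} and Proposition~\ref{prop1.2}, it remains to show that the center of $S$ is trivial. Let $z$ be central, and write $zy_0=\lambda y_0$ with $\lambda\in\Lambda$. The edges $y_0$ and $zy_0$ have the same stabilizer in $\Gamma$, so $\lambda$ normalizes $F$. It follows that $\lambda_{xP}=\lambda_P$ for all $x\in F$ and all vertices $P$ of $T$, that is, $\lambda\in C$.

For $c\in C$, the permutation $\rho_c:\gamma F\mapsto\gamma cF$ of $E(Y)$ commutes with $\Gamma$, hence with $S$. Since $z$ acts as $\rho_\lambda$, we get $\lambda cF=c\lambda F$ for all $c\in C$. As $C\cap F=\{e\}$, the element $\lambda$ is central in $C\cong L\times L$. Thus $\lambda=e$ and $z=e$.

(4) This follows from (1)--(3), Theorem~\ref{thm:NST} and Lemma~\ref{lem:finite}.
\qed

\medskip
To distinguish $S$ from the algebraic and Kac--Moody groups we use its finite subgroups.

\begin{proposition}\label{prop:torsion}
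$\Lambda$ contains $\SL_3(\IF_q)^k$ for every $k$.
\end{proposition}

\begin{proof}
For $a\ne b$ and $\varphi:F/M_j\to\IF_q$, let $g^j_{ab}(\varphi)\in G(o)$ have the matrix $1+\varphi(P)E_{ab}$ at each vertex $P$ of type $j$, and $1$ elsewhere. Define functions $\varphi^j_k$ on $F/M_j$ by $\varphi^j_0=1$ and
\[
\varphi^j_{k+1}(m_1\cdots m_n)=\sum_{r\,:\ m_r\text{ of type }i}\varphi^i_k(m_1\cdots m_{r-1})\,\xi_d(m_r).
\]
The sum does not depend on the spelling of $m_1\cdots m_n$, because $\varphi^i_k$ is right $M_i$-invariant. These functions depend only on the last coordinates of the letters. By induction, $\varphi^j_k$ vanishes on words with fewer than $k$ letters. It takes the value $1$ on the alternating word of $k$ letters, all with value $\mathbf e_d$, which ends with type $i$. So for fixed $j$ the $\varphi^j_k$ are linearly independent.

We claim that $g^j_{ab}(\varphi^j_k)\in\Lambda$ whenever $a\ne d$. This is clear for $k=0$. Assume it for $k$, and let $h=g^i_{1d}(\varphi^i_k)\in\Lambda$. Then
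\[
\xi_1\big(\sigma_i(h(x))\big)=\xi_1\big(\sigma_i(x)\big)+\varphi^j_{k+1}(x).
\]
Neither $h$ nor $e^j_{ab}(\xi_1)$ changes the last coordinate of any letter. Checking letter by letter, we get
\[
h^{-1}\,e^j_{ab}(\xi_1)\,h=e^j_{ab}(\xi_1)\,g^j_{ab}(\varphi^j_{k+1}),
\]
which proves the claim.

Let $\mathcal A$ be the $\IF_q$-algebra of functions generated by $\varphi^1_0,\dots,\varphi^1_k$. It is isomorphic to $\IF_q^{\,m}$ for some $m>k$. Place $\SL_3(\IF_q)$ in the upper left corner of $L$. An element of $\SL_3(\mathcal A)$ then prescribes a matrix at each vertex of type $1$, and we prescribe the matrix $1$ at the vertices of type $2$. As $d\ge4$, the resulting elements of $G(o)$ change no last coordinates, so they preserve the functions in $\mathcal A$. We thus obtain an injective homomorphism $\SL_3(\mathcal A)\to G(o)$. Its image is generated by constant matrices and the $g^1_{ab}(\varphi^1_r)$ with $a,b\le3$ and $r\le k$, so it lies in $\Lambda$.
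\end{proof}

\medskip\n
{\bf Proof of Theorem~\ref{theo0.1} and of the corollaries.}
Theorem~\ref{theo0.1} follows from Theorem~\ref{thm:main} and the properties of $G$ recalled above.

\medskip
The lattice $\Lambda<S$ lies in the profinite group $G(o)$, so it is residually finite. As the stabilizer of an edge of $T$ it is commensurated by $\Gamma$, which is dense in $S$. By Proposition~\ref{prop:torsion} it contains elementary abelian $\ell$-groups of unbounded rank for at least two primes $\ell$, so it is not linear over any field.

Suppose that $S$ acts continuously, properly and cocompactly on a proper CAT(0) space. Every finite subgroup fixes a point, so it has a conjugate inside a fixed compact subset of $S$. This subset is covered by finitely many cosets of the pro-$p$ group $U$. Hence the finite subgroups of order prime to $p$ have bounded order, contrary to Proposition~\ref{prop:torsion}. This proves Corollary~\ref{cor0.2}. Simple algebraic groups over non-archimedean local fields and complete Kac--Moody groups over finite fields do have such actions, on their buildings, so $S$ is not one of them.

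\medskip
The quotient $\Gamma\backslash T$ is a single edge, so $\Gamma=H_1*_\Lambda H_2$, where $H_j$ is the stabilizer of the vertex $M_j$. The group $H_j$ contains $\Lambda$ with index $q^d$, so it is infinite, residually finite and has property (T). This proves Corollary~\ref{cor0.3}.

\medskip
Finally, let $T_1$ be the universal cover of $Y$, let $\Pi$ be the group of deck transformations, and let $G_1<\Aut T_1$ be the group of all lifts of elements of $S$. Put $T_2=T$ and $G_2=G$. Then $G_1/\Pi\cong S$. The local permutation groups of $G_1$ and $G_2$ are $L\wr V$ and $V\rtimes L$, both quasi-primitive. The preimage $\wt\Gamma$ of $\Gamma$ in $G_1\times G_2$ has dense projections and is simply transitive on $E(T_1)\times E(T_2)$.

The quasi-center of a closed, non-discrete, locally quasi-primitive group acts freely on the vertices \cite[Prop.~1.2.1]{BuMo1}. So $QZ(G_1)$ is a proper closed normal subgroup of $G_1$. It contains the discrete normal subgroup $\Pi$, and equals $\Pi$ because $S$ is topologically simple. This proves Corollary~\ref{cor0.4}.
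\qed

\begin{thebibliography}{BuMo3}

\bibitem[AmLa]{AmLa} M. Amir and N. Lazarovich, \emph{Simple lattices in products of Davis complexes}, arXiv:2605.09493.

\bibitem[BaSh]{BaSh} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. \textbf{163} (2006), 415--454.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property {\rm (T)}}, Cambridge University Press, 2008.

\bibitem[BuMo1]{BuMo1} M. Burger and S. Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES \textbf{92} (2000), 113--150.

\bibitem[BuMo2]{BuMo2} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem[BuMo3]{BuMo3} M. Burger and S. Mozes, \emph{Lattices in products of trees and a theorem of H.C. Wang}, arXiv:1305.4922.

\bibitem[CaKa]{CaKa} P.-E. Caprace and M. Kassabov, \emph{Tame automorphism groups of polynomial rings with property {\rm (T)} and infinitely many alternating group quotients}, arXiv:2210.00730.

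\bibitem[CaLe]{CaLe} P.-E. Caprace and A. Le Boudec, \emph{Bounding the covolume of lattices in products}, Compos. Math. \textbf{155} (2019); arXiv:1805.04469.

\bibitem[CaRe]{CaRe} P.-E. Caprace and B. R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. \textbf{176} (2009), 169--221.

\bibitem[CaVa]{CaVa} P.-E. Caprace and J. Vast, \emph{Ascending chains of irreducible lattices, bi-reversible automata and affine arithmetic groups}, arXiv:2607.14856.

\bibitem[DyJa]{DyJa} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem[ErJa]{ErJa} M. Ershov and A. Jaikin-Zapirain, \emph{Property {\rm (T)} for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[GlMo]{GlMo} Y. Glasner and S. Mozes, \emph{Automata and square complexes}, Geom. Dedicata \textbf{111} (2005), 43--64.

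\bibitem[Ka]{Ka} M. Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. \textbf{5} (2011), 445--477.

\bibitem[LeWi]{LeWi} J. L\'ecureux and S. Witzel, \emph{The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings}, arXiv:2605.06163.

\bibitem[Ma]{Ma} G.A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Ra]{Ra} N. Radu, \emph{New simple lattices in products of trees and their projections}, arXiv:1712.01091.

\bibitem[Ri]{Ri} K.A. Ribet, \emph{On $\ell$-adic representations attached to modular forms}, Invent. Math. \textbf{28} (1975), 245--275.

\bibitem[Ti]{Ti} J. Tits, \emph{Sur le groupe des automorphismes d'un arbre}, in: Essays on topology and related topics, Springer, 1970, 188--211.

\bibitem[Wi]{Wi} D.T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. \textbf{82} (2007), 683--724.

\end{thebibliography}

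\end{document}
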